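\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\D{\mathbb{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\f{\varphi}
\def\NA{\mathrm{NA}}

\title[CscK metrics on log terminal spaces]{Constant scalar curvature K\"ahler metrics on log terminal spaces}
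\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a compact K\"ahler klt pair, every finite energy minimiser of the Mabuchi functional is a singular K\"ahler metric of constant scalar curvature. In particular, coercivity implies existence. This extends the theorem of Chen and Cheng to log terminal singularities, with no hypothesis on smoothings or resolutions. We deduce that every divisorially stable polarised klt pair carries such a metric, which is the existence half of a singular Yau--Tian--Donaldson correspondence. The metrics are limits of solutions to a modified equation on a resolution, in K\"ahler classes where the exceptional divisors shrink.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Two existence theorems organise the theory of canonical metrics on a compact K\"ahler manifold. By Donaldson and Uhlenbeck--Yau, a stable vector bundle carries a hermitian Yang--Mills connection. By Chen and Cheng \cite{CC1,CC2}, a K\"ahler class with coercive Mabuchi functional contains a metric of constant scalar curvature (cscK for short). Birational geometry and moduli theory both call for versions of these results over singular spaces, and the natural way to reach them is to work on a blow-up, in classes that give small volume to the exceptional divisors. For bundles this works in both directions. Connections can be lifted to a blow-up, as in the work of Clarke and Tipler \cite{CT}, and singular connections can be produced by letting the exceptional divisors shrink, as in the work of Bando and Siu \cite{BS} (see \cite{Jin} for a recent extension). For cscK metrics, the second direction has been available only for special resolutions. In this paper we carry it out for all log terminal singularities.

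Let $Y$ be a connected normal compact complex space of dimension $n\geq 2$ with a K\"ahler form $\om$. Let $B$ be an effective $\Q$-divisor, possibly zero, such that $(Y,B)$ is Kawamata log terminal (klt). We set
$$
Y^\circ=Y_{\mathrm{reg}}\setminus\mathrm{Supp}(B),
$$
and denote by $\mu$ the adapted measure of a smooth hermitian metric on $K_Y+B$. Following \cite{PTT}, a {\it singular cscK metric} in $[\om]$ is a positive current $\om_\f=\om+dd^c\f$, with $\f$ bounded, that restricts to a smooth K\"ahler metric of constant scalar curvature on $Y^\circ$. We will require in addition that $\log(\om_\f^n/\mu)$ be bounded, so that the volume form has exactly the singularities prescribed by $(Y,B)$. The Mabuchi functional $M$ of the pair is defined on the space $\cE^1$ of potentials of finite energy (see Section \ref{sec:csck} for definitions).

\begin{theorem}
\label{theo:intro}
Let $(Y,B)$ be a compact klt pair and $\om$ a K\"ahler form on $Y$. Then every minimiser of $M$ on $\cE^1$ defines a singular cscK metric. In particular, if $M$ is coercive, then $[\om]$ contains a singular cscK metric.
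\end{theorem}

In the projective case, the analytic hypothesis can be replaced by an algebraic one. We use the divisorial stability of Boucksom and Jonsson \cite{BJ23}, recalled in Section \ref{sec:stability}. It is equivalent to uniform K-stability with respect to filtrations.

\begin{theorem}
\label{theo:ytd}
Let $(Y,B)$ be a projective klt pair and $L$ an ample $\Q$-line bundle. If $(Y,B;L)$ is divisorially stable, then the Mabuchi functional of $c_1(L)$ is coercive, and $c_1(L)$ contains a singular cscK metric.
\end{theorem}

\begin{remark}
The singularities need not be isolated or smoothable, and $B$ need not have normal crossings. In Theorem \ref{theo:intro}, $Y$ need not be projective. Our results concern existence and regularity: we do not address uniqueness, nor the converse implications.
\end{remark}

Here are some consequences. Since Theorem \ref{theo:intro} only asks for a minimiser, automorphisms cause no extra difficulty.

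\begin{corollary}
\label{cor:aut}
Let $G$ be a group of automorphisms of $(Y,B)$ preserving $[\om]$. If $M$ is $G$-invariant and coercive modulo $G$, then $[\om]$ contains a singular cscK metric.
\end{corollary}

The next two statements provide examples. On a manifold, the first follows from the K\"ahler--Einstein case and the implicit function theorem, a tool that is not available here. The second is due to Jian, Shi and Song \cite{JSS} in the smooth case.

\begin{corollary}
\label{cor:fano}
If $(Y,B)$ is a K-stable log Fano pair, then every rational ample class close enough to $-c_1(K_Y+B)$ contains a singular cscK metric.
\end{corollary}

\begin{corollary}
\label{cor:minimal}
Let $(Y,B)$ be a compact klt pair with $K_Y+B$ semi-ample, and $\om_Y$ a K\"ahler form. Then $c_1(K_Y+B)+s[\om_Y]$ contains a singular cscK metric for $0<s\ll 1$.
\end{corollary}

We end with a comparison to earlier work. For $Y$ smooth and $B=0$, the regularity of minimisers was conjectured in \cite{DR} and proved in \cite{BDL,CC2}, while Theorem \ref{theo:ytd} is due to Li \cite{Li} (see \cite{BJ23}, and \cite{BJ25,DZ} for converses). Cone singularities along a smooth divisor were studied in \cite{Zheng}, and the singular K\"ahler--Einstein case in \cite{EGZ,BBEGZ,LTW}. The results closest to Theorem \ref{theo:intro} are those of Pan, T\^o and Trusiani \cite{PTT}, who deduce existence from coercivity when $Y$ has a $\Q$-Gorenstein smoothing, and of Pan and T\^o \cite{PT}, who assume a resolution whose anticanonical bundle satisfies a relative positivity condition. Both obtain the metric as a limit of genuine cscK metrics. On a resolution, those come from the work of Boucksom, Jonsson and Trusiani \cite{BJT} (see also \cite{Sze}), which extends the blow-up theorems of \cite{AP,SS} and needs the resolution to be of Fano type.

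Our approach does not look for cscK metrics on the resolution. We regularise the measure $\mu$, but keep in the equation the Ricci form pulled back from $Y$. The estimates of Chen and Cheng then hold uniformly, given a bound on the entropy. The price is that the corresponding functional need not be convex or coercive. However, the exceptional divisors have degree zero with respect to $\om$, which is also the reason why slopes of pulled back bundles behave well in \cite{BS,CT}. This forces the defect of convexity to tend to zero on bounded potentials. A degree argument on a sublevel set of a penalised entropy then replaces the continuity method.

\subsection*{Outline:} Section \ref{sec:setup} collects the background on the Mabuchi functional and on stability. In Section \ref{sec:resolution} we introduce the modified equation and bound the defect of convexity. Its solutions are estimated in Section \ref{sec:approximate}. The degree argument and the proof of Theorem \ref{theo:intro} are in Section \ref{sec:degree}. Theorem \ref{theo:ytd} and the corollaries are proved in Section \ref{sec:ytd}.

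\section{Preliminaries}
\label{sec:setup}

We refer to \cite{BBEGZ,BJT} for the material in Section \ref{sec:csck}, and to \cite{BJ22,BJ23} for Section \ref{sec:stability}, which is not used before Section \ref{sec:ytd}. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Ricci form of a volume form is $-dd^c$ of the logarithm of its local density. We write $\tr_\f$ for the trace with respect to a K\"ahler form $\om_\f$, and $\Delta_\f=\tr_\f dd^c$.

\subsection{The cscK equation}
\label{sec:csck}

Fix a smooth hermitian metric on $K_Y+B$, with curvature $-\rho$. Its adapted measure $\mu$ is a smooth volume form on $Y^\circ$ with $\Ric(\mu)=\rho$. It has finite mass since the pair is klt, and we normalise this mass to be $1$. As $\rho$ is smooth on $Y$, we have $\pm\rho\leq C\om$.

Let $\pi:X\to Y$ be a log resolution, obtained by blowing up centers that lie over $Y\setminus Y^\circ$. We omit $\pi^*$ from the notation, so that $\om$ is a semi-positive and big form on $X$. Set $V=\int_X\om^n$ and $\MA(\f)=V^{-1}\om_\f^n$. For a bounded $\om$-psh function $\f$ and a smooth closed real $(1,1)$-form $\eta$ on $X$, define
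$$
E(\f)=\frac{1}{(n+1)V}\sum_{j=0}^n\int_X\f\,\om_\f^j\wedge\om^{n-j},\qquad
E^\eta(\f)=\frac1V\sum_{j=0}^{n-1}\int_X\f\,\eta\wedge\om_\f^j\wedge\om^{n-1-j},
$$
and $J^\eta=E^\eta-\bar\eta E$, where $\bar\eta=nV^{-1}\int_X\eta\wedge\om^{n-1}$. The first variation of $J^\eta$ is $(\tr_\f\eta-\bar\eta)\MA(\f)$. The entropy is $H(\f)=\int Fe^F\mu\geq 0$ if $\MA(\f)=e^F\mu$, and $H(\f)=+\infty$ if $\MA(\f)$ has no density. We set
$$
M^\eta=H-J^\eta,\qquad M=M^\rho .
$$
Then $M$ is the Mabuchi functional. Its Euler--Lagrange equation on $Y^\circ$ is
\begin{equation}
\label{eq:csck}
\MA(\f)=e^F\mu,\qquad \Delta_\f F=\tr_\f\rho-\bar\rho .
\end{equation}
Since $\Ric(\om_\f)=\rho-dd^cF$, this says that $\om_\f$ has scalar curvature $\bar\rho$.

The space $\cE^1$ carries the Darvas distance $d_1$, which induces the strong topology and satisfies $d_1(\f,u)=E(\f)-E(u)$ when $\f\geq u$. Both $E$ and $\MA$ are strongly continuous. We call $\f$ {\it normalised} if $\sup\f=0$. The following facts will be used.

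\begin{enumerate}
\item[(P1)] The quantity $I(\f,u):=E(\f)-E(u)-\int(\f-u)\MA(\f)$, which is Aubin's $I-J$, is non-negative. It satisfies $I(\f,u)\leq nI(u,\f)$ and a quasi-triangle inequality, and it defines the strong topology on normalised potentials. A normalised $\f\in\cE^1$ is determined by $\MA(\f)$ and has zero Lelong numbers on $X$ \cite[Sections 1 and 2]{BBEGZ}.
\item[(P2)] $H$ is lower semi-continuous, and the normalised potentials with $H\leq C$ form a strongly compact set \cite[Theorem 2.17]{BBEGZ}.
\item[(P3)] If $\pm\eta\leq C\om$, then $J^\eta$ extends to $\cE^1$, and for some $a\in(0,1)$,
$$
|J^\eta(\f)-J^\eta(u)|\leq C'\,d_1(\f,u)^a\max\{d_1(\f,0),d_1(u,0)\}^{1-a}.
$$
Indeed, $|E^\eta(\f)-E^\eta(u)|$ is controlled by the integrals $\int|\f-u|\,\om\wedge\om_\f^j\wedge\om_u^{n-1-j}$, which satisfy this bound by \cite[Section 1.2]{BJT}.
\end{enumerate}

We say that $M$ is {\it coercive} if $M(\f)\geq\delta\,(\sup\f-E(\f))-C$ for some $\delta>0$. Coercivity modulo $G$ is the same inequality with $\sup\f-E(\f)$ replaced by its infimum over the $G$-orbit of $\om_\f$. If $M$ is coercive, a normalised minimising sequence is $d_1$-bounded, hence has bounded entropy by (P3). By (P2), $M$ then has a minimiser.

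Finally, recall the consequence of Jensen's inequality
\begin{equation}
\label{eq:jensen}
\int g\,\MA(\f)\leq H(\f)+\log\int e^g\mu .
\end{equation}

\subsection{Divisorial stability}
\label{sec:stability}

Assume here that $\om$ is the curvature of a smooth metric on an ample line bundle $L$. Sections $s_i\in H^0(Y,mL)$ without common zeros, together with numbers $\lambda_i\in\Q$, define a {\it Fubini--Study function} on valuations and a ray of $\om$-psh functions:
$$
f(v)=\frac1m\max_i\,(\lambda_i-v(s_i)),\qquad f_t=\frac1m\log\sum_ie^{\lambda_it}|s_i|^2 .
$$
By \cite[Lemma 3.9]{BHJ}, applied on $X$, the limits
$$
E^\NA(f)=\lim_{t\to\infty}t^{-1}E(f_t),\qquad R^\NA(f)=-\lim_{t\to\infty}t^{-1}J^\rho(f_t)
$$
exist and are intersection numbers on the associated test configuration. They are the non-Archimedean Monge--Amp\`ere energy of $f$ and the energy part of its non-Archimedean Mabuchi functional.

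A {\it divisorial measure} $\xi$ is a probability measure supported on finitely many valuations $c\cdot\mathrm{ord}_D$, with $D$ a prime divisor over $Y$ and $c\in\Q_{\geq0}$. Its energy is
$$
\|\xi\|_L=\sup_f\Big(E^\NA(f)-\int f\,d\xi\Big).
$$
This is a differentiable function of the ample class $L$, and we denote by $\nabla\|\xi\|_L$ its derivative in the direction $K_Y+B$. Let $A_{Y,B}$ be the log discrepancy.

\begin{definition}[\cite{BJ23}]
$(Y,B;L)$ is {\it divisorially stable} if there is $\sigma>0$ such that, for all divisorial measures $\xi$,
$$
\beta(\xi):=\int A_{Y,B}\,d\xi+\nabla\|\xi\|_L\geq\sigma\|\xi\|_L .
$$
\end{definition}

By \cite[Section 2]{BJ23}, $\nabla\|\cdot\|_L$ takes the value $R^\NA(f)$ at the Monge--Amp\`ere measure of $f$, and it is H\"older continuous for the natural quasi-metric on measures. The quasi-distance from $\xi$ to that measure is comparable to $e(\xi,f):=\|\xi\|_L-E^\NA(f)+\int f\,d\xi$. Thus, for some $a\in(0,1)$ and $C$ independent of $\xi$ and $f$,
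\begin{equation}
\label{eq:NAholder}
\big|\nabla\|\xi\|_L-R^\NA(f)\big|\leq C\,e(\xi,f)^a\big(\|\xi\|_L+e(\xi,f)\big)^{1-a}.
\end{equation}

\section{Geometry of the resolution}
\label{sec:resolution}

We may assume that $X\setminus Y^\circ=\bigcup_iD_i$ is a simple normal crossing divisor. Write
$$
K_X=\pi^*(K_Y+B)+\sum_ia_iD_i,\qquad a_i>-1.
$$
As $B$ is effective, a divisor with $a_i>0$ is exceptional. Hence
\begin{equation}
\label{eq:degreezero}
a_i>0\quad\Longrightarrow\quad D_i\cdot[\om]^{n-1}=0 .
\end{equation}
Let $\sigma_i$ be the canonical section of $\mathcal O(D_i)$. We can choose hermitian metrics, with $|\sigma_i|\leq1$ and curvatures $\theta_i$, and small numbers $b_i>0$, such that $\theta:=\om-\sum b_i\theta_i$ is a K\"ahler form on $X$. Then
$$
\psi:=\sum_ib_i\log|\sigma_i|^2\qquad\text{satisfies}\qquad\om+dd^c\psi=\theta\ \text{ on }Y^\circ .
$$
Moreover $\mu=\prod|\sigma_i|^{2a_i}\nu$, for a smooth volume form $\nu$ on $X$ with $\Ric(\nu)=\rho-\sum a_i\theta_i$.

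\subsection{The modified equation}
\label{sec:modified}

For $\ep\in(0,1]$, we set
$$
\om_\ep=\om+\ep\theta,\qquad\mu_\ep=c_\ep\prod_i(|\sigma_i|^2+\ep)^{a_i}\,\nu,
$$
where $c_\ep\to1$ makes $\mu_\ep$ a probability measure. The densities $\mu_\ep/\nu$ are dominated by a fixed function in $L^p(\nu)$, for some $p>1$. Let $\cH_\ep$ be the space of smooth K\"ahler potentials for $\om_\ep$. A subscript $\ep$ on the objects of Section \ref{sec:csck} means that $(\om,\mu)$ is replaced by $(\om_\ep,\mu_\ep)$. For $\f\in\cH_\ep$ we write $\om_\f=\om_\ep+dd^c\f$. The critical points of $M^\eta_\ep$ are the solutions of
\begin{equation}
\label{eq:system}
\MA_\ep(\f)=e^F\mu_\ep,\qquad\Delta_\f F=\tr_\f\eta-\bar\eta_\ep .
\end{equation}
Even for $\eta=\rho$, this is not the cscK equation on $X$, because
$$
\Ric(\mu_\ep)=\rho-\sum_ia_iT_{i,\ep},\qquad T_{i,\ep}:=\theta_i+dd^c\log(|\sigma_i|^2+\ep)\geq\frac{\ep}{|\sigma_i|^2+\ep}\,\theta_i .
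$$
The coefficient of $\theta_i$ on the right is bounded and tends to $0$ locally uniformly on $Y^\circ$, while $|\psi|$ is an exhaustion of $Y^\circ$. So there are numbers $\delta_\ep\to0$ with
\begin{equation}
\label{eq:Tlower}
T_{i,\ep}\geq-\delta_\ep(1+|\psi|)\,\theta .
\end{equation}
This will be combined with the Chern--Levine--Nirenberg inequality \cite[Chapter III, Section 3]{Dem}: if $\f_1,\dots,\f_n$ are $\om_\ep$-psh and bounded by $R$, then
\begin{equation}
\label{eq:CLN}
\int_X(1+|\psi|)\,(\theta+\om_{\f_1})\wedge\dots\wedge(\theta+\om_{\f_n})\leq C_R,
\end{equation}
with $C_R$ independent of $\ep\in[0,1]$.

\begin{definition}
Let $\ep_j\to0$. Normalised potentials $\f_j\in\cH_{\ep_j}$ {\it converge tamely} to $\f$ if $\f_j$ and $F_j=\log(\MA_{\ep_j}(\f_j)/\mu_{\ep_j})$ are uniformly bounded, and $\f_j\to\f$ in $C^\infty_{\mathrm{loc}}(Y^\circ)$.
\end{definition}

\begin{lemma}
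\label{lem:tame}
In that case $\f$ extends to a bounded normalised $\om$-psh function, $\om_\f$ is K\"ahler on $Y^\circ$, and $\MA(\f)=e^F\mu$ with $F=\lim F_j$ bounded. Moreover $H_{\ep_j}(\f_j)\to H(\f)$, $E_{\ep_j}(\f_j)\to E(\f)$, and $J^{\eta_j}_{\ep_j}(\f_j)\to J^\eta(\f)$ whenever $\eta_j\to\eta$ smoothly.
\end{lemma}

\begin{proof}
The $\f_j$ converge in $L^1(X)$, which gives the extension and its normalisation. All the integrands converge locally uniformly on $Y^\circ$. By (\ref{eq:CLN}), the mixed Monge--Amp\`ere measures involved give mass $O(1/k)$ to $\{\psi<-k\}$, uniformly in $j$. The result follows, as $\f_j$ and $F_j$ are uniformly bounded.
\end{proof}

\subsection{The defect of convexity}
\label{sec:defect}

Let $\f,u\in\cH_\ep$, and let $(\f_s)_{s\in[0,1]}$ be the weak geodesic from $\f$ to $u$ \cite{Chen}. We view it as an $S^1$-invariant function $\Phi$ on $X\times\Sigma$, where $\Sigma=[0,1]\times S^1$. It is of class $C^1$, the current $\Om=\om_\ep+dd^c\Phi$ is positive with bounded coefficients, and $|\dot\f_s|\leq\|u-\f\|_\infty$. The energy is affine along it, so that $E_\ep(u)-E_\ep(\f)=\int\dot\f_0\MA_\ep(\f)$.

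For a smooth closed $(1,1)$-form $\gamma$, set
$$
\cR(\gamma)=E_\ep^\gamma(u)-E_\ep^\gamma(\f)-\int_X\dot\f_0\,\tr_\f\gamma\;\MA_\ep(\f).
$$
The function $s\mapsto E^\gamma_\ep(\f_s)$ is $C^1$, its derivative at $0$ is the last integral, and its $dd^c$ on $\Sigma$ is the fibre integral of $V_\ep^{-1}\gamma\wedge\Om^n$ (see \cite{BB}). By Taylor's formula, for a universal $c>0$,
\begin{equation}
\label{eq:taylor}
\cR(\gamma)=\frac{c}{V_\ep}\int_{X\times\Sigma}(1-s)\,\gamma\wedge\Om^n .
\end{equation}

The next proposition is the key to our argument. The treatment of the forms $T_{i,\ep}$ is inspired by Guenancia's proof of the semistability of tangent sheaves \cite{Gue}.

\begin{proposition}
\label{prop:almostmin}
For each $R>0$ there is a function $o_R(\ep)$, tending to $0$ with $\ep$, with the following property. Let $\f\in\cH_\ep$ solve (\ref{eq:system}) for some $\eta\leq\rho$, and let $u\in\cH_\ep$. If $|\f|\leq R$ and $|u|\leq R$, then
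$$
M^\eta_\ep(\f)\leq M^\eta_\ep(u)+o_R(\ep).
$$
\end{proposition}

\begin{proof}
Set $\gamma=\Ric(\mu_\ep)-\eta$. Then $M_\ep^\eta=\mathcal K+J^\gamma_\ep$, where $\mathcal K=H_\ep-J_\ep^{\Ric(\mu_\ep)}$ is, up to a constant, the usual Mabuchi functional of the manifold $(X,\om_\ep)$. By (\ref{eq:system}), the scalar curvature $S$ of $\om_\f$ and its average satisfy $S-\bar S=\tr_\f\gamma-\bar\gamma_\ep$. The convexity of $\mathcal K$ and the slope inequality of Berman and Berndtsson \cite[Theorem 1.1 and Lemma 3.5]{BB} give
$$
\mathcal K(u)-\mathcal K(\f)\geq-\int_X\dot\f_0\,(S-\bar S)\MA_\ep(\f).
$$
Therefore
$$
M^\eta_\ep(u)-M^\eta_\ep(\f)\geq\cR(\gamma)=\cR(\rho-\eta)-\sum_ia_i\cR(T_{i,\ep}).
$$
The first term is non-negative by (\ref{eq:taylor}). We bound the others according to the sign of $a_i$.

{\it Case $a_i>0$.} By (\ref{eq:Tlower}), $\pm T_{i,\ep}\leq T_{i,\ep}+2\delta_\ep(1+|\psi|)\theta$. Recall that
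$$
E^\gamma_\ep(u)-E^\gamma_\ep(\f)=V_\ep^{-1}\sum_{j=0}^{n-1}\int_X(u-\f)\,\gamma\wedge\om_u^j\wedge\om_\f^{n-1-j}
$$
for any closed $\gamma$, and that $|u-\f|$ and $|\dot\f_0|$ are at most $2R$. Hence
\begin{align*}
|\cR(T_{i,\ep})|&\leq CR\,\max_j\int_X\big(T_{i,\ep}+2\delta_\ep(1+|\psi|)\theta\big)\wedge\om_u^j\wedge\om_\f^{n-1-j}\\
&\leq CR\,\big(D_i\cdot[\om_\ep]^{n-1}+2C_R\delta_\ep\big),
\end{align*}
which tends to $0$ by (\ref{eq:degreezero}).

{\it Case $a_i\leq0$.} Only a lower bound is needed. By (\ref{eq:Tlower}) and (\ref{eq:taylor}),
$$
\cR(T_{i,\ep})\geq-C\delta_\ep\int_{X\times\Sigma}(1+|\psi|)\,\theta\wedge\Om^n .
$$
The $\om_\ep$-psh function $\max\{\f-2Rs,\,u+2R(s-1)\}$ lies below $\Phi$ and agrees with it at $s=0$ and $s=1$. We can thus use it to extend $\Phi$ to an $\om_\ep$-psh function on $X\times(-1,2)\times S^1$, bounded by $3R$. The Chern--Levine--Nirenberg inequality on this larger manifold bounds the last integral in terms of $R$ alone.
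\end{proof}

\section{The approximate solutions}
\label{sec:approximate}

We now show that solutions of (\ref{eq:system}) with bounded entropy subconverge tamely. Throughout this section, $\f\in\cH_\ep$ is a normalised solution, and we assume that for some $\lambda\geq1$,
\begin{equation}
\label{eq:hyp}
\pm\eta\leq(\lambda-1)\,\om_\ep,\qquad H_\ep(\f)\leq H_0 .
\end{equation}
In particular $|\bar\eta_\ep|\leq n\lambda$. Constants may depend on $\lambda$ and $H_0$, but not on $\ep$. The method is that of Chen and Cheng \cite{CC1}, which was adapted to other degenerate situations in \cite{PTT,PT}. We give the proofs because $\Ric(\mu_\ep)$ is not uniformly bounded on either side.

\subsection{Uniform estimates}
\label{sec:uniform}

By the uniform Skoda theorem and H\"older's inequality, there are $\alpha\in(0,1)$ and $p>1$ such that the densities $e^{-\alpha w}\mu_\ep/\nu$ are bounded in $L^p(\nu)$, uniformly in $\ep$ and in the normalised $w\in\cH_\ep$. By the uniform version of Ko{\l}odziej's estimate \cite{EGZ,DP}, for normalised $u,w\in\cH_\ep$,
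\begin{equation}
\label{eq:kolodziej}
\MA_\ep(u)\leq C e^{-\alpha w}\mu_\ep\quad\Longrightarrow\quad\|u\|_\infty\leq C',
\end{equation}
where $C'$ only depends on $C$.

\begin{proposition}
\label{prop:C0}
We have $\|\f\|_\infty+\|F\|_\infty\leq C$.
\end{proposition}

\begin{proof}
We follow the version of the argument of \cite{CC1} due to Deruelle and Di Nezza (see \cite{DJL}), with an auxiliary equation in the style of \cite{GL}. By Yau's theorem there are normalised $u_0,u_1,u_2\in\cH_\ep$ with
$$
\MA_\ep(u_0)=\mu_\ep,\quad\MA_\ep(u_1)=c_1e^{-\alpha\f}\mu_\ep,\quad\MA_\ep(u_2)=c_2\sqrt{1+F^2}\,e^F\mu_\ep .
$$
The normalising constants lie in $[C^{-1},1]$; for $c_2$ this is the entropy bound. By (\ref{eq:kolodziej}), $u_0$ and $u_1$ are bounded. Set $\delta=\alpha/2$ and $\kappa=\delta/\lambda\leq1/2$.

{\it Step 1 : $\kappa u_2-\f\leq C$.} At a maximum point of $\kappa u_2+(1-\kappa)u_1-\f$, we have $\om_\f\geq\kappa\om_{u_2}+(1-\kappa)\om_{u_1}$. Taking determinants gives, at this point,
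$$
1\geq\kappa^nc_2\sqrt{1+F^2},\qquad e^F\geq(1-\kappa)^nc_1e^{-\alpha\f}.
$$
So $F$, and then $-\f$, are bounded above there. As $u_1,u_2\leq0$, the maximum is bounded above, and the claim follows because $u_1$ is bounded.

{\it Step 2 : upper bound for $F$.} By (\ref{eq:hyp}) and the arithmetic-geometric inequality,
$$
\Delta_\f(F+\delta u_2-\lambda\f)\geq\delta\tr_\f\om_{u_2}-C\geq n\delta\,(c_2|F|)^{1/n}-C .
$$
Thus $F\leq C$ at a maximum point of $F+\lambda(\kappa u_2-\f)$. By Step 1 this maximum is bounded above, so $F\leq C-\delta u_2$ everywhere. Both $\MA_\ep(\f)$ and $\MA_\ep(u_2)$ are then at most
$$
C(1+e^{2F})\mu_\ep\leq C'e^{-\alpha u_2}\mu_\ep .
$$
By (\ref{eq:kolodziej}), $\f$ and $u_2$ are bounded, and hence $F\leq C$.

{\it Step 3 : lower bound for $F$.} Similarly,
$$
\Delta_\f(F+\lambda\f-u_0)\leq C-\tr_\f\om_{u_0}\leq C-ne^{-F/n}.
$$
So $F\geq-C$ at a minimum point of $F+\lambda\f-u_0$. This concludes the proof, since $\f$ and $u_0$ are bounded.
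\end{proof}

\subsection{Interior estimates}
\label{sec:interior}

Set $\tau=\tr_\f\theta$. Norms and inner products are taken with respect to $\om_\f$ unless otherwise indicated. As $\theta$ is a fixed K\"ahler form on $X$, the Chern--Lu inequality reads
\begin{equation}
\label{eq:chernlu}
\Delta_\f\log\tau\geq\tau^{-1}\langle\Ric(\om_\f),\theta\rangle-C\tau .
\end{equation}

\begin{lemma}
\label{lem:Lp}
For every $p\geq1$, $\tau$ is bounded in $L^p_{\mathrm{loc}}(Y^\circ)$, uniformly in $\ep$.
\end{lemma}

\begin{proof}
For a real $(1,1)$-form $\gamma$, set $P(\gamma)=\tr_\f\gamma-\tau^{-1}\langle\gamma,\theta\rangle$. Diagonalising $\theta$ shows that $0\leq P(\gamma)\leq\tr_\f\gamma$ when $\gamma\geq0$, and that
\begin{equation}
\label{eq:P}
\tau P(\gamma)\,\om_\f^n=n(n-1)\,\gamma\wedge\theta\wedge\om_\f^{n-2}.
\end{equation}
We denote by $P(f,g)$ the symmetric bilinear form with $P(f,f)=P(df\wedge d^cf)$. Thus $0\leq P(f,f)\leq|\nabla f|^2:=\tr_\f(df\wedge d^cf)$.

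To deal with $\Ric(\mu_\ep)$ we use a device of P\u aun \cite{Pau}. The function $\ell=\sum|a_i|\log(|\sigma_i|^2+\ep)$ satisfies
$$
\ell\leq C,\qquad dd^c\ell\geq-C\theta,\qquad\Ric(\mu_\ep)+dd^c\ell\geq-C\theta .
$$
Hence $\tau^{-1}\langle\Ric(\mu_\ep),\theta\rangle\geq-\Delta_\f\ell-C\tau$. As $\Ric(\om_\f)=\Ric(\mu_\ep)-dd^cF$ and $|\Delta_\f F|\leq C(\tau+1)$, Inequality (\ref{eq:chernlu}) gives
\begin{equation}
\label{eq:logtau}
\Delta_\f(\log\tau+\ell)\geq P(dd^cF)-C\tau-C .
\end{equation}
Let $\Lambda\geq p$ be a large constant, and define on $Y^\circ$
$$
Z=F+\lambda\f-\psi-\ell/\Lambda,\qquad w=\log\tau-\Lambda Z .
$$
From (\ref{eq:hyp}) and $dd^c\psi=\theta-\om$, we get
$$
\Delta_\f(F+\lambda\f-\psi)\leq C-\tau,\qquad dd^cF\geq dd^cZ-\lambda\om_\f-C\theta .
$$
Together with (\ref{eq:logtau}), this yields a constant $C_1$, independent of $\Lambda$, such that
\begin{equation}
\label{eq:w}
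\Delta_\f w\geq P(dd^cZ)+(\Lambda-C_1)\tau-C_1\Lambda .
\end{equation}

We multiply by $e^{pw}$ and integrate against $\om_\f^n$. The function $e^{pw}$ is the product of $\prod|\sigma_i|^{2p\Lambda b_i}$ by a smooth function on $X$, so for $\Lambda$ large there are no boundary terms. The left hand side gives $-p\int e^{pw}|\nabla w|^2$. Since $e^{pw}/\tau=e^{(p-1)w-\Lambda Z}$, Equation (\ref{eq:P}) and Stokes' theorem give
\begin{align*}
\int e^{pw}P(dd^cZ)&=\int e^{pw}\big(\Lambda P(Z,Z)-(p-1)P(w,Z)\big)\\
&\geq-\frac{(p-1)^2}{4\Lambda}\int e^{pw}P(w,w)\ \geq\ -p\int e^{pw}|\nabla w|^2 .
\end{align*}
Taking $\Lambda\geq2C_1$, we deduce from (\ref{eq:w}) that $\int e^{pw}\tau\leq2C_1\int e^{pw}$. The contribution of $\{\tau\geq4C_1\}$ to the right hand side is absorbed on the left. On the complement $w$ is bounded above, because $Z$ is bounded below. Hence $\int\tau^{p+1}e^{-p\Lambda Z}\om_\f^n\leq C$. This proves the lemma, as $Z$ and $\log(\om_\f^n/\theta^n)$ are uniformly bounded on compact subsets of $Y^\circ$.
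\end{proof}

\begin{proposition}
\label{prop:interior}
If moreover $\eta$ stays in a bounded set of smooth forms on $X$, then $\f$ and $F$ are bounded in $C^\infty_{\mathrm{loc}}(Y^\circ)$, uniformly in $\ep$.
\end{proposition}

\begin{proof}
We work on a coordinate ball that is relatively compact in $Y^\circ$. Write $\eta=dd^ch$ with $h$ bounded in $C^\infty$, and set $G=F-h$. Then $G$ is bounded,
$$
\Delta_\f G=-\bar\eta_\ep,\qquad\Ric(\om_\f)=\gamma-dd^cG,
$$
and $\gamma=\Ric(\mu_\ep)-\eta$ satisfies $\pm\gamma\leq C\theta$ on the ball. Let $Q=|\nabla G|^2$. In a unitary frame, Bochner's formula gives
$$
e^{-G/2}\Delta_\f(e^{G/2}Q)=\sum_{i,j}\Big(\big|G_{ij}+\tfrac12G_iG_j\big|^2+|G_{i\bar j}|^2+\gamma_{i\bar j}G_{\bar i}G_j\Big)-\tfrac12\bar\eta_\ep Q .
$$
Here, as in \cite{CC1}, the weight cancels the term $G_{i\bar j}G_{\bar i}G_j$ coming from the Ricci curvature. On the other hand, (\ref{eq:chernlu}) gives
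$$
\Delta_\f\tau\geq-|dd^cG|\,\tau-C\tau^2\geq-e^{G/2}|dd^cG|^2-C'\tau^2 .
$$
Thus $U=e^{G/2}Q+\tau+1$ satisfies
\begin{equation}
\label{eq:U}
\Delta_\f U\geq-C(1+\tau)U .
\end{equation}

The volume forms of $\om_\f$ and $\theta$ are comparable on the ball, so $\tau^{-1}\theta\leq\om_\f\leq C\tau^{n-1}\theta$. Let $\zeta$ be a cut-off function. Testing (\ref{eq:U}) against $\zeta^2U^{q-1}$, for $q\geq2$, we find
$$
\int|\nabla(\zeta U^{q/2})|^2\leq Cq\int(1+\tau)(\zeta^2+|d\zeta|_\theta^2)\,U^q .
$$
Fix $1<r<r'<n/(n-1)$. We have a Sobolev embedding $W^{1,s}\subset L^{2r'}$ for $\theta$, with some $s<2$. By Lemma \ref{lem:Lp}, H\"older's inequality removes the powers of $\tau$ on both sides, and
$$
\|\zeta^2U^q\|_{L^{r'}}\leq Cq\,\|(\zeta^2+|d\zeta|_\theta^2)U^q\|_{L^r}.
$$
Moser iteration, followed by the usual interpolation, bounds $U$ on smaller balls by its local $L^1$ norm. The latter is bounded, since testing $\Delta_\f G=-\bar\eta_\ep$ against $\zeta^2G$ gives $\int\zeta^2Q\leq C\int(1+\tau)$.

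So $\om_\f$ is locally uniformly equivalent to $\theta$, and $F$ is locally uniformly Lipschitz. The Evans--Krylov estimate with H\"older right hand side \cite{Wang} bounds $\f$ in $C^{2,a}$ for some $a>0$. Schauder estimates, applied alternately to the two equations in (\ref{eq:system}), give the result.
\end{proof}

\begin{remark}
\label{rem:fixed}
For fixed $\ep$, the same proofs with $\psi=\ell=0$ and $\om_\ep$ in place of $\theta$ bound $\f$ and $F$ in $C^\infty(X)$, with constants depending on $\ep$. This is the original estimate of \cite{CC1,CC2}. Note also that the relation between $\nu$ and $\rho$ has not been used in this section, so the estimates hold for any smooth volume form $\nu$.
\end{remark}

\subsection{Limits of approximate solutions}
\label{sec:limits}

We call {\it test potential} a normalised $u\in\cE^1$ such that $\MA(u)=e^g\mu$ with $g\in C^\infty(X)$.

\begin{lemma}
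\label{lem:test}
Every test potential is the tame limit of a family $u_\ep\in\cH_\ep$ as $\ep\to0$. Every normalised $u\in\cE^1$ of finite entropy is a strong limit of test potentials $u_k$ with $H(u_k)\to H(u)$.
\end{lemma}

\begin{proof}
Let $u_\ep$ be the normalised potential whose Monge--Amp\`ere measure is proportional to $e^g\mu_\ep$. It solves (\ref{eq:system}) with $\eta=0$ and $F=0$, for the volume form $e^g\nu$. By the above estimates, any sequence with $\ep\to0$ subconverges tamely. The limit is the given test potential by (P1).

For the second claim, write $\MA(u)=f\mu$. By truncating and smoothing, we find smooth positive probability densities $f_k\to f$ in $L^1(\mu)$ with $\int f_k\log f_k\,\mu\to\int f\log f\,\mu$. The corresponding test potentials exist by \cite{EGZ}. They form a relatively compact set by (P2), and $u$ is their only limit point by (P1).
\end{proof}

\begin{proposition}
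\label{prop:limit}
Let $\ep_j\to0$, and let $\eta_j\leq\rho$ be closed forms converging smoothly to $\eta$. Let $\f_j$ be normalised solutions of (\ref{eq:system}) for $(\ep_j,\eta_j)$, satisfying (\ref{eq:hyp}) with fixed $\lambda$ and $H_0$. Then a subsequence converges tamely to a minimiser of $M^\eta$ on $\cE^1$.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:C0} and \ref{prop:interior}, a subsequence has a tame limit $\f$. Let $u$ be a test potential. The functions $\f_j$ and $u_{\ep_j}$ are uniformly bounded, so Proposition \ref{prop:almostmin} and Lemma \ref{lem:tame} give $M^\eta(\f)\leq M^\eta(u)$. As $\pm\eta\leq(\lambda-1)\om$, this extends to all $u\in\cE^1$ by (P3) and Lemma \ref{lem:test}.
\end{proof}

\section{The degree argument}
\label{sec:degree}

We now prove Theorem \ref{theo:intro}. In this section $u$ is a normalised minimiser of $M$. In particular it has finite entropy.

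\subsection{Producing solutions}
\label{sec:producing}

Let $v$ be a smooth function on $Y$ such that $\om+dd^cv$ is a K\"ahler form on $Y$, and let $A>0$ be such that $\rho+A(\om+dd^cv)\geq0$. For $t\in[0,1]$, set
$$
\eta_{t,\ep}=t\rho-(1-t)A\,(\om_\ep+dd^cv),\qquad N_\ep=H_\ep+A\,I_\ep(\,\cdot\,,v),\qquad N=N_0 .
$$
Then $\eta_{t,\ep}\leq\rho$, and these forms satisfy the first condition in (\ref{eq:hyp}) for some $\lambda$ independent of $t$ and $\ep$. Also $N_\ep\geq H_\ep$. Comparing first variations shows that $I_\ep(\cdot,v)$ and $J_\ep^{\om_\ep+dd^cv}$ differ by a constant. Hence, up to a constant,
\begin{equation}
\label{eq:path}
M_\ep^{\eta_{t,\ep}}=tM_\ep+(1-t)N_\ep .
\end{equation}
As in Lemma \ref{lem:tame}, $N_\ep$ converges to $N$ along tamely convergent sequences. We fix the level
$$
K=N(u)+1 .
$$

\begin{lemma}
\label{lem:barrier}
Let $t_0<1$. For $\ep$ small enough, there is no $t\in[0,t_0]$ for which (\ref{eq:system}), with $\eta=\eta_{t,\ep}$, has a solution satisfying $N_\ep(\f)=K$.
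\end{lemma}

\begin{proof}
Otherwise, Proposition \ref{prop:limit} and (\ref{eq:path}) provide $t\leq t_0$ and a minimiser $\f$ of $tM+(1-t)N$ with $N(\f)=K$. But $M(\f)\geq M(u)$ and $t<1$, so $N(\f)\leq N(u)<K$, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:degree}
Let $t_0<1$. For $\ep$ small enough, Equation (\ref{eq:system}) with $\eta=\eta_{t_0,\ep}$ has a solution $\f\in\cH_\ep$ with $N_\ep(\f)<K$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the Banach space of functions $G\in C^{3,1/2}(X)$ with $\int G\,\nu=0$. By the Aubin--Yau theorem, for each $G\in\mathcal B$ there is a unique K\"ahler potential $\f_G\in C^{5,1/2}$ such that
$$
\MA_\ep(\f_G)=e^{A(\f_G-v)+G}\mu_\ep .
$$
It depends continuously on $G$. On bounded subsets of $\mathcal B$ it is bounded in $C^{5,1/2}$, and the metrics are uniformly equivalent. Set $\chi=\rho+A(\om_\ep+dd^cv)$, and define $\cT(G)\in\mathcal B$ by
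$$
\Delta_{\f_G}\cT(G)=\tr_{\f_G}\chi-\bar\chi_\ep .
$$
By Schauder estimates, $\cT:\mathcal B\to\mathcal B$ is continuous and compact. If $G=t\cT(G)$, then $\f_G$ is smooth by elliptic regularity, and it solves (\ref{eq:system}) for $\eta_{t,\ep}$, with $F=A(\f_G-v)+G$.

By Remark \ref{rem:fixed}, the solutions of $G=t\cT(G)$ with $t\in[0,1]$ and $N_\ep(\f_G)\leq K$ satisfy $\|G\|<R_\ep$ for some $R_\ep>0$. Consider the bounded open set
$$
\cU=\{G\in\mathcal B\ :\ N_\ep(\f_G)<K,\ \|G\|<R_\ep\}.
$$
By Lemma \ref{lem:barrier}, for $\ep$ small and $t\leq t_0$, the map $t\cT$ has no fixed point on $\partial\cU$.

We check that $0\in\cU$. Let $\f_0$ be the potential associated to $G=0$. For any $w\in\cH_\ep$, Inequality (\ref{eq:jensen}) with $g=A(\f_0-v)$ gives
$$
N_\ep(w)\geq A\big(E_\ep(\f_0)-E_\ep(v)+I_\ep(w,\f_0)\big),
$$
with equality for $w=\f_0$. So $\f_0$ minimises $N_\ep$. By Lemma \ref{lem:test}, there is a test potential on which $N<K$, and hence $N_\ep(\f_0)<K$ for $\ep$ small.

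The Leray--Schauder degree of $\mathrm{Id}-t\cT$ on $\cU$ is thus equal to $1$ for all $t\in[0,t_0]$, and $t_0\cT$ has a fixed point in $\cU$.
\end{proof}

\subsection{Regularity of minimisers}
\label{sec:regularity}

\begin{proof}[Proof of Theorem \ref{theo:intro}]
{\it Step 1 : existence.} Choose $t_j\to1$, and then $\ep_j\to0$ small enough for Proposition \ref{prop:degree} to apply. The forms $\eta_{t_j,\ep_j}$ converge to $\rho$. By Proposition \ref{prop:limit}, the solutions subconverge tamely to a minimiser $\f$ of $M$, and
\begin{equation}
\label{eq:close}
H(\f)+A\,I(\f,v)\leq H(u)+A\,I(u,v)+1 .
\end{equation}
The limit solves (\ref{eq:csck}) on $Y^\circ$, with $\f$ and $F$ bounded. So $\om_\f$ is a singular cscK metric. Since a coercive $M$ has a minimiser, the choice $v=0$ already proves the last assertion of the theorem.

Note that for $j$ large, (\ref{eq:hyp}) holds with $H_0=H(\f)+1$ and with a constant $\lambda$ depending only on $\rho$ and $\om$. Likewise, each $C^k$ norm of $\eta_{t_j,\ep_j}$ is eventually bounded in terms of $\rho$ alone. Hence the bounds for $\f$ and $F$ in $L^\infty$ and in $C^\infty_{\mathrm{loc}}(Y^\circ)$ depend only on an upper bound for $H(\f)$, and not otherwise on $v$ or $A$.

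{\it Step 2 : regularity of $u$.} We let $v$ approach $u$, in the spirit of \cite{BDL,CC2}. By \cite{ChoChoi}, an $\om$-psh function on a normal compact K\"ahler space is a decreasing limit of continuous ones. Together with Richberg's theorem, this provides smooth K\"ahler potentials $v_k$ on $Y$ with $I(u,v_k)\to0$. Apply Step 1 to $v_k$ and to an admissible constant $A_k\geq k$, and call $\f_k$ the resulting minimiser. By (\ref{eq:close}),
$$
I(\f_k,v_k)\leq I(u,v_k)+\frac{H(u)+1}{k}\longrightarrow0,
$$
so $\f_k\to u$ strongly by (P1). Then $H(\f_k)=M(u)+J^\rho(\f_k)$ is bounded. By Step 1, the $\f_k$ and the corresponding $F_k$ are uniformly bounded, and bounded in $C^\infty_{\mathrm{loc}}(Y^\circ)$. Passing to the limit, $u$ is bounded, smooth on $Y^\circ$, and solves (\ref{eq:csck}) with $F$ bounded.
\end{proof}

\section{From stability to coercivity}
\label{sec:ytd}

We turn to Theorem \ref{theo:ytd}. By scaling, we may assume that $L$ is very ample. We suppose that $M$ is not coercive, and produce divisorial measures that contradict stability. The strategy comes from \cite{BBJ,Li}. On a singular variety, approximation by multiplier ideals has to be done on $X$, and the resulting error must be estimated.

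\subsection{Approximating a destabilising ray}
\label{sec:ray}

First, $M$ is convex along psh geodesics between bounded potentials of finite entropy. Indeed, on bounded potentials, integration by parts gives, up to a constant,
$$
M=M_X-\sum_ia_iJ^{[D_i]}.
$$
Here $M_X$ is the Mabuchi functional of the nef and big class $[\om]$ on $X$, which is convex by Di Nezza and Lu \cite{DNL}. The terms with $a_i>0$ vanish by (\ref{eq:degreezero}). For the others, $E^{[D_i]}$ is a non-negative multiple of the Monge--Amp\`ere energy of the restriction to $D_i$, which is convex, and $E$ is affine.

By Lemma \ref{lem:test}, there are test potentials $u_j$ with $M(u_j)\leq T_j/j-j$, where $T_j=-E(u_j)$. By (P3), $T_j\to\infty$. Parametrise the geodesic from $0$ to $u_j$ by $t\in[0,T_j]$. It lies between $u_j$ and $0$, so it is normalised, and along it $E=-t$ and $M\leq C+t/j$. By (P2), (P3) and Ascoli's theorem, these geodesics subconverge to a ray $(\f_t)_{t\geq0}$ in $\cE^1$ such that, for $t\geq1$,
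\begin{equation}
\label{eq:ray}
\sup\f_t=0,\qquad E(\f_t)=-t,\qquad M(\f_t)\leq C,\qquad H(\f_t)\leq Ct .
\end{equation}
Setting $t=-\log|z|^2$, the ray defines an $S^1$-invariant $\om$-psh function $\Phi\leq0$ on $X\times\D$, where $\D$ is the unit disc. We write $m_t=\MA(\f_t)$. Note that $\int|\f_t|\,m_t\leq(n+1)t$.

\begin{lemma}
\label{lem:approxray}
For every $\kappa>0$, there is a Fubini--Study function $f$ such that, for an unbounded set of $t$,
$$
\int(f_t-\f_t)_+\,m_t\leq\kappa t,\qquad E(\f_t)-E(f_t)\leq\kappa t .
$$
For those $t$, we have $d_1(f_t,\f_t)\leq3\kappa t$.
\end{lemma}

\begin{proof}
We start with an observation. Let $W=(W_t)$ be an $S^1$-invariant function such that $e^W$ is integrable near $X\times\{0\}$. Then $\int_Xe^{W_t}\nu\leq e^t$ for all $t$ outside a set of finite measure. As $\mu/\nu\in L^p(\nu)$, H\"older's inequality gives $\int e^{(W_t)_+/q}\mu\leq Ce^t$ for those $t$, where $q$ is the conjugate exponent. By (\ref{eq:jensen}) and (\ref{eq:ray}),
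\begin{equation}
\label{eq:observation}
\int(W_t)_+\,m_t\leq Ct,
\end{equation}
with $C$ independent of $W$.

{\it Step 1 : truncation.} Fix a large integer $l$. By (P1), $\Phi$ has zero Lelong numbers away from $\{z=0\}$. So, near $X\times\{0\}$, the multiplier ideal $\cJ(l\Phi)$ contains $z^{lR}$ for some integer $R\geq1$. Set $\f'_t=\max\{\f_t,-Rt\}$, and let $\Phi'$ be the corresponding $\om$-psh function. Applying (\ref{eq:observation}) to $W_t=l(-Rt-\f_t)$ gives
$$
\int(\f'_t-\f_t)\,m_t\leq Ct/l .
$$

{\it Step 2 : construction of $f$.} By Siu's uniform global generation theorem, there is an ample line bundle $L'$ on $X$ such that $\mathcal O(mL+L')\otimes\cJ(m\Phi')$ is globally generated for all $m$. By $S^1$-invariance, it is generated near $X\times\{0\}$ by finitely many sections $z^{\lambda_i}s_i$, with $s_i\in H^0(X,mL+L')$. Fix a positively curved metric on $L'$, and set $\chi_t=\log\sum e^{-\lambda_it}|s_i|^2$. Then $e^{\chi-m\Phi'}$ is integrable near $X\times\{0\}$, and the Ohsawa--Takegoshi theorem gives $\chi_t\geq m\f'_t-O(1)$. We refer to \cite[Section 5]{BBJ} for this construction. Here and below, $O(1)$ is bounded as $t\to\infty$.

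As $L$ is big on $X$, there are $k\geq1$ and a non-zero $\sigma\in H^0(X,kL-L')$, independent of $l$ and $m$. The function $\psi'=k^{-1}\log|\sigma|^2$ is $\om$-psh, and we may assume $\psi'\leq0$. The sections $\sigma s_i$ descend to sections of $(m+k)L$ on $Y$. Let $(e_j)$ be a basis of $H^0(Y,(m+k)L)$, and define $f$ by
$$
f_t=\frac1{m+k}\log\Big(\sum_ie^{-\lambda_it}|\sigma s_i|^2+e^{-2R(m+k)t}\sum_j|e_j|^2\Big).
$$
With $\delta=k/(m+k)$, we have
$$
(f_t-\f_t)_+\leq\frac1m(\chi_t-m\f'_t)_++\delta|\f_t|+(\f'_t-\f_t)+O(1).
$$
By (\ref{eq:observation}) and Step 1, for $t$ outside a set of finite measure,
\begin{equation}
\label{eq:upper}
\int(f_t-\f_t)_+\,m_t\leq C\Big(\frac1m+\delta+\frac1l\Big)t+O(1).
\end{equation}

{\it Step 3 : the energy of $f_t$.} We have $f_t\geq w_t-O(1)$, where
$$
w_t=\max\{(1-\delta)\f'_t+\delta\psi',\,-2Rt\}.
$$
As $|\f'_t|\leq Rt$, integration by parts gives $\int|\psi'|\MA(\f'_t)\leq CRt$. So the complement of the open set $O=\{\delta\psi'>-Rt\}$ has mass at most $C\delta$ for $\MA(\f'_t)$. On $O$, the function $w_t$ equals the first term in the maximum. Hence
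$$
\MA(w_t)-(1-\delta)^n\mathbf 1_O\MA(\f'_t)
$$
is a positive measure of mass at most $C\delta$. As $\f'_t-w_t\leq\min\{\delta|\psi'|,2Rt\}$, we obtain from (P1)
\begin{equation}
\label{eq:lower}
E(\f_t)-E(f_t)\leq\int(\f'_t-w_t)\MA(w_t)+O(1)\leq C\delta Rt+O(1).
\end{equation}

The constants $C$ in (\ref{eq:upper}) and (\ref{eq:lower}) do not depend on $l$, $R$ or $m$. Choosing first $l$ and then $m$ large gives the two inequalities. Finally, comparing both potentials to $\max\{f_t,\f_t\}$ and using (P1), we get
$$
d_1(f_t,\f_t)\leq2\int(f_t-\f_t)_+\,m_t+E(\f_t)-E(f_t)\leq3\kappa t. \qedhere
$$
\end{proof}

\subsection{The destabilising measures}
\label{sec:measures}

\begin{proof}[Proof of Theorem \ref{theo:ytd}]
Fix $\kappa\in(0,1)$ and $f$ as in Lemma \ref{lem:approxray}. All limits are taken along a sequence $t\to\infty$ given by that lemma, and we pass to subsequences freely. Since $I(0,\f_t)=t+O(1)$, (P1) allows us to assume that
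$$
t^{-1}\Big(E(\f_t)-\int\f_t\,m_t\Big)=t^{-1}I(\f_t,0)\longrightarrow e_0\in[1/n,n].
$$

Let $X'\to Y$ be a log resolution with a simple normal crossing divisor $\sum D'_j$ that contains the exceptional locus, the preimage of $B$, and the zeros of the sections defining $f$. Let $\sigma'_j$ be the canonical sections, with norms at most $1$, and let $A_j>0$ be the log discrepancy of $D'_j$. Set $y_j=-t^{-1}\log|\sigma'_j|^2$. For every $c<1$, the function $\prod|\sigma'_j|^{-2cA_j}$ is $\mu$-integrable. So (\ref{eq:jensen}) gives
\begin{equation}
\label{eq:entropyslope}
\lim\int\sum_jA_jy_j\;m_t\leq\lim t^{-1}H(\f_t)<\infty .
\end{equation}

Fix a large integer $d$, and set $k_j=\min\{d,\lfloor dy_j\rfloor/d\}$. For $t$ large, any point $x$ outside the divisor lies close to a unique connected component of $\bigcap_{k_j(x)>0}D'_j$. Let $v_t(x)$ be the monomial valuation with weights $k_j(x)$ along this component, or the trivial valuation if all the weights vanish. The maps $v_t$ take values in a fixed finite set of valuations of the form $c\cdot\mathrm{ord}_D$. Thus $(v_t)_*m_t$ subconverges to a divisorial measure $\xi$. Since $A_{Y,B}(v_t)=\sum A_jk_j\leq\sum A_jy_j$, we have
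\begin{equation}
\label{eq:Axi}
\int A_{Y,B}\,d\xi\leq\lim t^{-1}H(\f_t).
\end{equation}

Let $s$ be a section of a multiple of $L$, and $v=v_t(x)$. Near the center of $v$ on $X'$, $s$ lies in the ideal generated by the monomials of weight at least $v(s)$. As $|\sigma_j'(x)|^2\leq e^{-tk_j(x)}$, we get $|s(x)|^2\leq Ce^{-tv(s)}$, with $C$ independent of $x$ and $t$. So every Fubini--Study function $g$ satisfies $g_t\leq t\,g(v_t)+O(1)$. Using $I(\f_t,g_t)\geq0$, we deduce
$$
E^\NA(g)-\int g\,d\xi\leq\liminf t^{-1}\Big(E(g_t)-\int g_t\,m_t\Big)\leq e_0 .
$$
Hence $\|\xi\|_L\leq e_0$.

The sections defining $f$ have norms comparable to monomials in the $|\sigma'_j|$. So, for a constant $C_f$ independent of $d$, we have
$$
f(v_t)\leq t^{-1}f_t+C_f/d+O(1/t)\qquad\text{on }\{\max_jy_j\leq d\}.
$$
The complement of this set has $m_t$-mass at most $C_f/d$ by (\ref{eq:entropyslope}), and both $f$ and $t^{-1}f_t$ are bounded. For $d$ large, Lemma \ref{lem:approxray} then gives
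$$
E^\NA(f)-\int f\,d\xi\geq\lim t^{-1}\Big(E(f_t)-\int f_t\,m_t\Big)-\kappa\geq e_0-3\kappa .
$$
Therefore $e(\xi,f)\leq3\kappa$ and $1/n-3\kappa\leq\|\xi\|_L\leq n$.

By (\ref{eq:NAholder}), then by (P3) and $d_1(f_t,\f_t)\leq3\kappa t$, there are $a>0$ and constants independent of $\kappa$ such that
$$
\nabla\|\xi\|_L\leq R^\NA(f)+C\kappa^a\leq-\lim t^{-1}J^\rho(\f_t)+C'\kappa^a .
$$
Adding (\ref{eq:Axi}) and using (\ref{eq:ray}), we obtain
$$
\beta(\xi)\leq\lim t^{-1}M(\f_t)+C'\kappa^a\leq C'\kappa^a .
$$
For $\kappa$ small, this contradicts divisorial stability. So $M$ is coercive, and Theorem \ref{theo:intro} provides the metric.
\end{proof}

\subsection{Proof of the corollaries}
\label{sec:corol}

In Corollary \ref{cor:aut}, a minimising sequence can be moved by $G$ to a $d_1$-bounded one. It then has bounded entropy, so $M$ has a minimiser by (P2), and Theorem \ref{theo:intro} applies.

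For Corollary \ref{cor:fano}, a K-stable log Fano pair is uniformly K-stable by \cite{LXZ}. By \cite{BJ23}, it is then divisorially stable for $-(K_Y+B)$, and divisorial stability is an open condition on the ample class. We conclude by Theorem \ref{theo:ytd}.

It remains to prove Corollary \ref{cor:minimal}. Let $d$ be the Iitaka dimension of $K_Y+B$. We can choose the metric on $K_Y+B$ so that $\gamma=-\rho$ is semi-positive, of rank at most $d$, and of rank $d$ at a general point. Take $\om=\gamma+s\om_Y$. As $0\leq\gamma\leq\om_\ep$, the trace of $\gamma$ with respect to $\om_\ep$ lies in $[0,d]$. Let $u\in\cH_\ep$ be normalised, and apply (\ref{eq:taylor}) to the geodesic from $0$ to $u$, for which $\dot\f_0\leq0$. This gives
$$
E_\ep^\gamma(u)\geq d\int\dot\f_0\,\MA_\ep(0)=d\,E_\ep(u).
$$
By Lemmas \ref{lem:tame} and \ref{lem:test}, $J^\gamma\geq(d-\bar\gamma)E$ on normalised potentials of finite entropy. Expanding the intersection numbers in $s$ shows that $\bar\gamma\to d$ as $s\to0$.

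On the other hand, for $s\leq1$ all our potentials are $(\gamma+\om_Y)$-psh. By the uniform Skoda theorem and (\ref{eq:jensen}), there is $\alpha>0$, independent of $s$, such that for normalised $u$,
$$
H(u)\geq-\alpha\int u\,\MA(u)-C\geq-\alpha E(u)-C .
$$
Hence $M=H+J^\gamma$ is coercive as soon as $d-\bar\gamma<\alpha$, and the result follows from Theorem \ref{theo:intro}. \qed

\end{document}
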